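\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rk}[lem]{Remark}
\newcommand{\Pf}{\noindent{\em Proof.} }
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\par\medskip}
\newcommand{\Def}[1]{\medskip\noindent{\bf Definition #1} }
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title{On the $l$-Function and the Reduced Volume\\ without Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Perelman's $l$-function and reduced volume [P, \S7] are obtained by minimizing an energy over curves in the space-time of a Ricci flow. The computations behind the theory take place along a single minimizing curve. A global hypothesis enters because a minimizing sequence must be kept from escaping to infinity.

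Perelman assumed bounded curvature. Ye [Y] showed that a lower bound for the Ricci curvature suffices for the differential inequalities of $l$ and for the monotonicity and the upper bound of the reduced volume. His rigidity theorems require bounded curvature or a sign condition. Yokota [Yo] proved rigidity in the upper bound, and a gap theorem for ancient solutions, under a lower Ricci bound. Cheng and Zhang [CZ1] made the existence and confinement of minimizers a hypothesis, called $\cL$-completeness. Recently Huang and Peng [HP1], [HP2] proved entropy monotonicity and pseudolocality for all complete flows, by a method that bypasses this hypothesis.

Our aim is to show that the theory needs no curvature hypothesis at all. Let $g(\tau)$, $\tau\in[0,T)$, be any smooth backward Ricci flow with complete time slices, and normalize the reduced volume $V$ to be $1$ on ${\bf R}^n$. We prove the following.
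\begin{quote}\em
The flow is $\cL$-complete, $V\le1$, and $V$ is nonincreasing. If $V(\tau_1)=V(\tau_2)$ for some $\tau_1<\tau_2$, then the flow is the static Euclidean space on $[0,\tau_2]$.
\end{quote}

Here is an outline. Section 2 contains the main tool, Theorem \ref{heat}: a bounded solution of the heat equation with $1$-Lipschitz data at forward time $t=0$ satisfies
$$(\partial_tu)^2\le\Big(R+\frac n{2t}\Big)(1-|\nabla u|^2).$$
The idea of bounding $\partial_tu$ by the scalar curvature in order to control distances is due to Bamler and Zhang [BZ, Lemma 3.1]. For complete flows, [HP2, Lemma 3.1] gives a bound of this kind which depends on the Laplacian of the initial data. Ours does not, and so it can be applied to distance functions.

In Section 3 we deduce that
$$d(x,q,\tau)\le2\sqrt\tau\Big(\sqrt{l(x,\tau)+\kappa}+\sqrt{l(q,\tau)+\kappa}+\sqrt{2n}\Big),\qquad\kappa=\frac{n\tau}{6(T-\tau)},$$
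where the factor $2$ is optimal (Theorem \ref{growth}). This is the lower bound of [Y, Lemma 3.2] without the assumption of nonnegative curvature operator. For bounded curvature, Bamler's heat kernel bounds [B] give a quadratic lower bound for $l$ whose constants depend on the Nash entropy. No such dependence occurs here. The same estimate yields $\cL$-completeness.

Section 4 treats the differential inequalities for $l$, including one in the base point. Section 5 proves the monotonicity, the upper bound and the rigidity (Theorems \ref{mono} and \ref{rigid}). These contain Theorems 4.3, 4.4, 4.5, 4.9 and 4.10 of [Y].

In Section 6 we compare reduced volumes with different base points (Theorem \ref{base}). This leads to a quantitative form of the rigidity: if $V$ is close to $1$ at one base point, then the curvature is bounded nearby (Theorem \ref{epsreg}). Cheng and Zhang [CZ2] proved such a theorem using Bamler's compactness and structure theory, which is set up for bounded curvature. Our proof avoids that theory and applies to every complete flow. As a consequence, Yokota's gap theorem holds without the lower Ricci bound.

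\section{The Heat Equation on a Complete Flow}

Throughout the paper, $M$ is a connected manifold of dimension $n\ge2$, and $g(s)$, $s\in[0,T)$, $T\le\infty$, is a smooth solution of
\begin{equation}
\frac{\partial g}{\partial s}=2Ric
\end{equation}
such that every $g(s)$ is complete. Nothing else is assumed.

\medskip\noindent{\bf Notations} As in [Y], $d(\cdot,\cdot,s)$, $B_r(q,s)$ and $dq$ are the distance, the balls and the volume form of $g(s)$. The heat operator is $\Box=-\partial_s-\Delta$. In this section we fix $\tau\in(0,T)$, work on $M\times[0,\tau]$, and write $t=\tau-s$, so that $\Box=\partial_t-\Delta$. An {\it upper barrier} for a function $F$ at a point is a smooth function $\hat F\ge F$ near that point which agrees with $F$ at the point. Lower barriers are defined likewise. A continuous $F$ is a {\it subsolution} if at each point with $t>0$ it has a lower barrier with $\Box\hat F\le0$ there.

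\medskip
The first two lemmas are known localization devices, going back to [P, Lemma 8.3] and Chen [C]; see also [HP1, Proposition 2.2]. We include the proofs.

\begin{lem}\label{cutoff}
For $o\in M$, the function $r(q,s)=d(o,q,s)$ is continuous and proper on $M\times[0,\tau]$. There are a constant $C>0$ and a continuous proper function $\rho\ge0$ on $M\times[0,\tau]$ which has at each point an upper barrier with $|\nabla\hat\rho|\le1$ and $\Box\hat\rho\ge-C$ at that point.
\end{lem}
\Pf Fix $s_0$, $A>0$ and $\lambda\in(1,2)$. For $s$ near $s_0$ we have $\lambda^{-2}g(s_0)\le g(s)\le\lambda^2g(s_0)$ on the compact closure of $B_{3A}(o,s_0)$. A curve from $o$ which leaves this ball then has $g(s)$-length greater than $A$. Hence the ball contains $\{r(\cdot,s)\le A\}$, and $\min\{r(\cdot,s),A\}$ agrees with $\min\{r(\cdot,s_0),A\}$ up to a factor $\lambda$. This gives continuity, and properness follows by a finite covering of $[0,\tau]$.

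Suppose $r(q,s_0)>1$, and let $c$ be a unit speed minimal $g(s_0)$-geodesic from $o$ to $q$. Extend $\xi\in T_qM$ to a parallel field along $c$. Using the exponential map of $g(s_0)$, let $\hat r(\exp_q\xi,s)$ be the $g(s)$-length of the curve $a\mapsto\exp_{c(a)}(\min\{a,1\}\xi)$. This is an upper barrier for $r$. The variation formulas for length give, at $(q,s_0)$,
$$|\nabla\hat r|=1,\qquad\Box\hat r=-(n-1)-\int_0^1(1-a^2)Ric(c',c')\,da.$$
The last expression is bounded because $\{r\le1\}$ is compact. Take $\rho=\chi(r)$, where $\chi$ is smooth, $\chi=0$ on $[0,2]$, $0\le\chi'\le1$, and $\chi'=1$ on $[3,\infty)$. \qed

\begin{lem}\label{max}
{\rm(a)} A subsolution which is bounded above, and is nonpositive at $t=0$, is nonpositive.

{\rm(b)} Let $c>0$, and let $F$ be smooth with $\Box F\le-cF^2$ wherever $F>0$. Then $F\le1/(ct)$. If $F\le1/(c\delta)$ at $t=0$ for some $\delta>0$, then $F\le1/(c(t+\delta))$.
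\end{lem}
\Pf (a) Call the subsolution $F$ and let $\epsilon>0$. If $F-\epsilon(\rho+(C+1)t)$ is positive somewhere, it attains a positive maximum at a point with $t>0$. Passing to barriers there gives $0\le\Box(\hat F-\epsilon(\hat\rho+(C+1)t))\le-\epsilon$, which is absurd. Now let $\epsilon\to0$.

(b) For the first assertion put $\delta=0$. On $\{\rho<A\}$ set
$$U=\frac1{c(t+\delta)}+\frac{2CA+6}{c(A-\rho)^2}.$$
Replacing $\rho$ by $\hat\rho$ gives an upper barrier with
$$\Box\hat U\ge-\frac1{c(t+\delta)^2}-\frac{(2CA+6)^2}{c(A-\rho)^4}\ge-cU^2.$$
If $F-U$ is positive somewhere, it attains a positive maximum at a point with $t>0$ and $\rho<A$. There $0\le\Box(F-\hat U)\le-cF^2+cU^2<0$. Hence $F\le U$, and we let $A\to\infty$. \qed

Since $\Box R=2|Ric|^2\ge\frac2nR^2$, part (b) gives Chen's bound $R\ge-n/(2t)$. Letting $\tau\to T$ we obtain
\begin{equation}\label{chen}
R(\cdot,s)\ge-\frac n{2(T-s)}.
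\end{equation}

Let $K(x,\sigma;y,\tau)$, $\sigma<\tau$, be the minimal positive fundamental solution of $\Box$. It is the increasing limit of the Dirichlet kernels of an exhaustion, and it exists without curvature assumptions [Ch, Theorem 24.40]. Put $d\nu_{x,\sigma;\tau}=K(x,\sigma;y,\tau)\,dy$. For bounded continuous $\varphi$, the function
\begin{equation}\label{rep}
u(x,\sigma)=\int_M\varphi\,d\nu_{x,\sigma;\tau}
\end{equation}
is a bounded solution of $\Box u=0$ which attains the values $\varphi$ continuously at $\sigma=\tau$. By local parabolic regularity, it is smooth up to $\sigma=\tau$ if $\varphi$ is smooth. We set $\nu_{x,\tau;\tau}=\delta_x$. By Lemma \ref{max}(a), each $\nu_{x,\sigma;\tau}$ is a probability measure (cf.\ [KP]), and every bounded subsolution satisfies
\begin{equation}\label{compare}
F(x,\sigma)\le\int_MF(\cdot,\tau)\,d\nu_{x,\sigma;\tau}.
\end{equation}

\begin{theo}\label{heat}
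Let $u$ be a bounded smooth solution of $\Box u=0$ on $M\times[0,\tau]$ with $|\nabla u|\le1$ at $t=0$. Then $|\nabla u|\le1$ everywhere, and for $t>0$
\begin{equation}\label{key}
(\partial_tu)^2\le\Big(R+\frac n{2t}\Big)(1-|\nabla u|^2).
\end{equation}
\end{theo}
\Pf We use the standard identities
\begin{equation}\label{evol}
\Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad\Box\Delta u=2\langle Ric,\nabla^2u\rangle,\qquad\Box R=2|Ric|^2.
\end{equation}
Let $m>0$ be a bound for $|u|$ and put $F=(7m^2+u^2)|\nabla u|^2$. Then
$$\Box F=-2|\nabla u|^4-2(7m^2+u^2)|\nabla^2u|^2-8u\nabla^2u(\nabla u,\nabla u)\le-|\nabla u|^4\le-\frac{F^2}{64m^4}.$$
By Lemma \ref{max}(b), $|\nabla u|$ is bounded. Part (a), applied to $|\nabla u|^2-1$, then gives $|\nabla u|\le1$.

Next we derive a rough form of (\ref{key}). For $\lambda\in{\bf R}$ let
$$F_\lambda=-2(R+\lambda\Delta u)-\lambda^2(1-|\nabla u|^2).$$
Where $F_\lambda>0$ we have $|R+\lambda\Delta u|\ge F_\lambda/2$, and hence
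$$\Box F_\lambda=-2|Ric|^2-2|Ric+\lambda\nabla^2u|^2\le-\frac{F_\lambda^2}{2n}.$$
Thus $F_\lambda\le2n/t$. It follows that $2R+2n/t+2\lambda\Delta u+\lambda^2\ge0$ for every $\lambda$, that is,
\begin{equation}\label{rough}
(\Delta u)^2\le2R+\frac{2n}t.
\end{equation}

Finally, consider
$$H_\lambda=t^2R+\frac{nt}2+2\lambda t\Delta u+\lambda^2(1-|\nabla u|^2).$$
By (\ref{evol}) we obtain a perfect square, of the kind familiar from the expander entropy of [FIN]:
$$\Box H_\lambda=2\Big|t\,Ric+\lambda\nabla^2u+\frac g2\Big|^2\ge0.$$
By (\ref{rough}), $H_\lambda\ge\frac12(t\Delta u)^2+2\lambda t\Delta u-\frac{nt}2\ge-2\lambda^2-\frac{nt}2$, so $H_\lambda$ is bounded below. It is nonnegative at $t=0$. Lemma \ref{max}(a) gives $H_\lambda\ge0$ for every $\lambda$. The discriminant of this polynomial in $\lambda$ is therefore nonpositive, which is (\ref{key}). \qed

\Def{1} For an absolutely continuous path $\Gamma(a)=(\gamma(a),s(a))$ in $M\times[0,\tau]$ we set
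$$\cD_\tau(\Gamma)=\int\sqrt{|\gamma'|_{g(s)}^2+\Big(R+\frac n{2(\tau-s)}\Big)(s')^2}\;da.$$
The second term under the root is read as zero where $s'=0$. In particular $\cD_0$ is the $g(0)$-length. A curve $\gamma(s)$ in $M$ is identified with its graph. For a fixed path, $\cD_\tau(\Gamma)$ is nonincreasing in $\tau$. (The underlying space-time metric resembles the one in [P, \S6].)

\begin{cor}\label{dist}
If $\Gamma$ runs from $(x,\sigma)$ to $(q,\tau)$ in $M\times[0,\tau]$, then
\begin{equation}\label{W1}
\int_Md(q,y,\tau)\,d\nu_{x,\sigma;\tau}(y)\le\cD_\tau(\Gamma).
\end{equation}
In particular, if $\Gamma$ runs from $(x,\tau)$ to $(q,\tau)$, then
\begin{equation}\label{noshortcut}
d(x,q,\tau)\le\cD_\tau(\Gamma).
\end{equation}
\end{cor}
\Pf Let $\varphi$ be bounded and smooth with $|\nabla\varphi|_{g(\tau)}\le1$, and define $u$ by (\ref{rep}). By Theorem \ref{heat}, almost everywhere
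$$\Big|\frac d{da}u(\Gamma)\Big|\le|\nabla u||\gamma'|+\sqrt{1-|\nabla u|^2}\sqrt{R+\frac n{2t}}\;|s'|.$$
By the Cauchy--Schwarz inequality in ${\bf R}^2$, this is at most the integrand of $\cD_\tau$. Hence $\int\varphi\,d\nu_{x,\sigma;\tau}\le\varphi(q)+\cD_\tau(\Gamma)$. The function $\min\{d(q,\cdot,\tau),m\}$ is a uniform limit of such $\varphi$. Letting $m\to\infty$ gives (\ref{W1}). \qed

\section{Basic Properties of the $l$-Function I}

\Def{2} Let $0\le\sigma<\tau<T$ and $h=\tau-\sigma$. For absolutely continuous $\gamma:[\sigma,\tau]\to M$ put
$$\cL(\gamma)=\int_\sigma^\tau\sqrt{s-\sigma}\,(R+|\dot\gamma|^2)\,ds,\qquad l(p,\sigma;q,\tau)=\frac1{2\sqrt h}\inf\cL(\gamma),$$
where the infimum is over curves from $p$ to $q$. When the base $(p,0)$ is fixed we write $l(q,\tau)$. Statements for this base apply to any other base after a translation of time.

\begin{theo}\label{growth}
Let $\tau\in(0,T)$ and $\kappa=\frac{n\tau}{6(T-\tau)}$, with $\kappa=0$ if $T=\infty$. Then $l(\cdot,\tau)\ge-\kappa$, and for all $x,q\in M$
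\begin{equation}\label{quad}
d(x,q,\tau)\le2\sqrt\tau\Big(\sqrt{l(x,\tau)+\kappa}+\sqrt{l(q,\tau)+\kappa}+\sqrt{2n}\Big).
\end{equation}
\end{theo}
\Pf By (\ref{chen}), $R\ge-k$ on $[0,\tau]$ with $k=\frac n{2(T-\tau)}$. For $\gamma:[\sigma,\tau]\to M$, the Cauchy--Schwarz inequality gives
\begin{align}
\cD_\tau(\gamma)&\le\sqrt{2nh}+\int_\sigma^\tau\sqrt{|\dot\gamma|^2+R+k}\;ds\nonumber\\
&\le\sqrt{2nh}+\Big(2\sqrt h\int_\sigma^\tau\sqrt{s-\sigma}\,(|\dot\gamma|^2+R+k)\,ds\Big)^{1/2}.\label{DL}
\end{align}
For $\sigma=0$ the quantity in the large parentheses equals $4\tau(\cL(\gamma)/(2\sqrt\tau)+\kappa)$, and it is nonnegative. Take curves from $(p,0)$ to $(x,\tau)$ and to $(q,\tau)$. Apply (\ref{noshortcut}) to the reverse of the first followed by the second, and take the infimum over both curves. \qed

\begin{rk}\rm
On ${\bf R}^n$ we have $l=|q-p|^2/(4\tau)$, so the factor $2$ in (\ref{quad}) cannot be lowered. The order $\sqrt n$ of the additive term is also optimal. On the shrinking round sphere, curves which are constant for $s\ge1$ give $l\le n/2+o(1)$ as $\tau\to\infty$, while the diameter is asymptotic to $\pi\sqrt{2(n-1)\tau}$. So $\sqrt{2n}$ cannot be replaced by a number below $\frac\pi2\sqrt{2(n-1)}-\sqrt{2n}$.
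\end{rk}

\begin{prop}\label{confine}
Let $\bar\tau<T$, $\Lambda>0$, and let $E\subset M$ be compact. All curves $\gamma:[\sigma,\tau]\to M$ with $0\le\sigma<\tau\le\bar\tau$, $\gamma(\sigma)\in E$ and $\cL(\gamma)\le\Lambda$ lie in one compact subset of $M$.
\end{prop}
\Pf Choose $k\ge0$ with $R\ge-k$ on $[0,\bar\tau]$. Apply (\ref{DL}) to $\gamma|_{[\sigma,s]}$. Since the integrand there is nonnegative,
$$\cD_s(\gamma|_{[\sigma,s]})\le\sqrt{2n\bar\tau}+\big(2\sqrt{\bar\tau}(\Lambda+k\bar\tau^{3/2})\big)^{1/2}.$$
The constant curve at $\gamma(\sigma)$ on $[\sigma,s]$ also has bounded $\cD_s$, because $R$ is bounded on $E\times[0,\bar\tau]$. By (\ref{noshortcut}), $d(\gamma(\sigma),\gamma(s),s)$ is bounded independently of $\gamma$ and $s$. The claim follows from Lemma \ref{cutoff}. \qed

It is convenient to put $\beta(\theta)=\gamma(\sigma+h\theta^2)$ for $\theta\in[0,1]$. Then
\begin{equation}
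\frac{\cL(\gamma)}{2\sqrt h}=\cA_{\sigma,\tau}(\beta):=\int_0^1\Big(\frac{|\beta'|^2}{4h}+h\theta^2R\Big)d\theta,
\end{equation}
with all quantities taken at time $\sigma+h\theta^2$. The $\cL$-geodesic equation reads
\begin{equation}\label{geo}
\nabla_\theta\beta'+4h\theta\,Ric(\beta')-2h^2\theta^2\nabla R=0.
\end{equation}
The {\it initial vector} of a solution is $v=\lim_{s\to\sigma}\sqrt{s-\sigma}\,\dot\gamma=\beta'(0)/(2\sqrt h)$. Where $h$, $Ric$ and $\nabla R$ are bounded, (\ref{geo}) gives
\begin{equation}\label{speed}
\Big|\frac d{d\theta}|\beta'|^2\Big|\le C(1+|\beta'|^2).
\end{equation}

\begin{prop}\label{exist}
Let $Z=\{(p,\sigma;q,\tau):0\le\sigma<\tau<T\}$. For each $z\in Z$ the infimum $l(z)$ is attained, and each minimizer is a smooth solution of (\ref{geo}). If $z_j\to z$ in $Z$, then any minimizers $\beta_j$ for $z_j$ subconverge smoothly on $[0,1]$ to a minimizer for $z$.
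\end{prop}
\Pf Perturbing the endpoints of a competitor shows that $l$ is upper semicontinuous, and hence locally bounded above. It is locally bounded below by (\ref{chen}). Let $z$ range over a compact set. By Proposition \ref{confine}, the competitors with $\cA\le l(z)+1$ lie in a fixed compact subset of $M$. On this subset the metrics are uniformly equivalent and the curvature and its derivatives are bounded. So these competitors are bounded in $H^1$, and the direct method yields a minimizer. Minimizers solve (\ref{geo}) and are smooth by the usual regularity argument.

Each minimizer has $|\beta'|\le C$ for some $\theta$. By (\ref{speed}) and (\ref{geo}), all its derivatives are then uniformly bounded on $[0,1]$. A limit of minimizers is minimal by the upper semicontinuity of $l$. \qed

\begin{rk}\rm
These two propositions say that the flow is $\cL$-complete. Confinement holds equally for the weight $\sqrt s$ on $[\sigma,\tau]$, since $\sqrt s\ge\sqrt{s-\sigma}$.

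If the flow is smooth up to a finite time $T$, confinement also holds on $[\sigma,T]$ for fixed $\sigma$ and both endpoints in $E$. Indeed, let $N$ be a compact neighborhood of $E$, and suppose that $\gamma$ meets $\partial N$ for the last time at $T-\delta$, with $\delta$ small. By (\ref{chen}), $\Lambda\ge\cL(\gamma)\ge c/\delta-C|\log\delta|-C$. Hence $\gamma$ lies in $N$ on a fixed interval $[T-\delta_0,T]$, and Proposition \ref{confine} applies to the rest of $\gamma$.
\end{rk}

\section{Basic Properties of the $l$-Function II}

The computations in the endpoint $(q,\tau)$ below are those of [P, \S7], and their use through barriers follows [Y, \S2]. We arrange them so that the base point can vary too.

\Def{3} Let $\beta$ be a minimizer for $z=(p,\sigma;q,\tau)$. Let $E_1,\dots,E_n$ solve $\nabla_\theta E_i=-2h\theta\,Ric(E_i)$ along $\beta$ and be orthonormal at $\theta=0$. They remain orthonormal for $g(\sigma+h\theta^2)$. Using the exponential map of this metric, set, for small $a,b\in{\bf R}^n$,
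$$\beta_{a,b}(\theta)=\exp_{\beta(\theta)}\Big(\sum_i((1-\theta)a_i+\theta b_i)E_i\Big).$$
The formula
$$\hat l(\beta_{a,b}(0),\sigma';\beta_{a,b}(1),\tau')=\cA_{\sigma',\tau'}(\beta_{a,b})$$
defines an upper barrier $\hat l$ for $l$ at $z$. Here $a$ and $b$ are normal coordinates at $p$ and at $q$.

\begin{prop}\label{lip}
The function $l$ is locally Lipschitz and locally semiconcave on $Z$.
\end{prop}
\Pf By Proposition \ref{exist}, for $z$ in a compact subset of a chart the barriers are defined on neighborhoods of a uniform size and have uniform $C^2$ bounds. Thus $l(z')\le l(z)+\xi_z\cdot(z'-z)+C|z'-z|^2$ for all nearby pairs $z,z'$, with $|\xi_z|\le C$. Both claims follow. \qed

\begin{lem}\label{ident}
At the point $z$ we have $\nabla_q\hat l=\dot\gamma(\tau)$, $\nabla_p\hat l=-v/\sqrt h$, and
\begin{align}
\hat l_\tau+\Delta_q\hat l&=\frac{n}{2h}-\frac{\hat l}h,\label{i1}\\
\hat l_\tau-\Delta_q\hat l&=-|\nabla_q\hat l|^2+R(q,\tau)-\frac n{2h},\label{i2}\\
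\hat l_\sigma+\Delta_p\hat l&=|\nabla_p\hat l|^2+\frac n{2h}.\label{i3}
\end{align}
\end{lem}
\Pf The gradients are given by the first variation formula. For the rest we translate and rescale so that $\sigma=0$ and $\tau=1$. Along $\beta$ put
$$e=\tfrac14|\beta'|^2-\theta^2R,\qquad G=\tfrac12Ric(\beta',\beta')+\theta^2\partial_sR.$$
Then $e(0)=|\nabla_p\hat l|^2$ and $e(1)=|\nabla_q\hat l|^2-R$, and (\ref{geo}) gives $e'=-2\theta(G+R)$. Differentiating $\cA_{\sigma,\tau}(\beta)$ in the two times yields
$$\hat l_\tau=\int_0^1(-e+\theta^2G)\,d\theta,\qquad\hat l_\sigma=\int_0^1(e+(1-\theta^2)G)\,d\theta.$$

For a field $Y$ along $\beta$, vary $\beta(\theta)$ along the $g(\theta^2)$-geodesic with velocity $Y(\theta)$. The second variation of $\cA$ is (cf.\ [P, (7.7)])
\begin{align*}
I(Y,Y)=\int_0^1\Big(&\tfrac12|\nabla_\theta Y|^2-\tfrac12\langle Rm(Y,\beta')\beta',Y\rangle+\theta^2\nabla^2R(Y,Y)\\
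&-2\theta(\nabla_YRic)(Y,\beta')+\theta(\nabla_{\beta'}Ric)(Y,Y)\Big)d\theta.
\end{align*}
The last two terms come from the time derivative of the connection. No integration by parts is involved, so $Y$ need not vanish at the ends. Take $Y=\phi E_i$ and sum over $i$. The $\nabla Ric$ terms cancel by the contracted Bianchi identity. Since $\partial_sR=-\Delta R-2|Ric|^2$, we get
$$\sum_iI(\phi E_i,\phi E_i)=\int_0^1\Big(\frac n2(\phi')^2-2\theta\phi\phi'R-\phi^2G\Big)d\theta.$$
This equals $\Delta_q\hat l$ for $\phi=\theta$, and $\Delta_p\hat l$ for $\phi=1-\theta$. Consequently
\begin{align*}
\hat l_\tau+\Delta_q\hat l&=\frac n2-\int_0^1(e+2\theta^2R)\,d\theta=\frac n2-\hat l,\\
\hat l_\tau-\Delta_q\hat l&=-\frac n2-\int_0^1(\theta e)'\,d\theta=-\frac n2-e(1),\\
\hat l_\sigma+\Delta_p\hat l&=\frac n2-\int_0^1((1-\theta)e)'\,d\theta=\frac n2+e(0).
\end{align*}
These are the three identities. \qed

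From now until Section 6 the base $(p,0)$ is fixed.

\begin{theo}\label{weak}
Almost everywhere on $M\times(0,T)$ we have
\begin{equation}\label{HJ}
2l_\tau+|\nabla l|^2-R+\frac l\tau=0.
\end{equation}
The inequalities
$$l_\tau-\Delta l+|\nabla l|^2-R+\frac n{2\tau}\ge0,\qquad2\Delta l-|\nabla l|^2+R+\frac{l-n}\tau\le0$$
hold in the sense of distributions, the first on $M\times(0,T)$ and the second on each time slice. Moreover, $\min l(\cdot,\tau)\le n/2$ for every $\tau$.
\end{theo}
\Pf The first derivatives of $l$ agree with those of $\hat l$ wherever they exist. Also $\Delta l\le\Delta\hat l$ wherever $l(\cdot,\tau)$ has a second order expansion, which is almost everywhere by Aleksandrov's theorem. So (\ref{i1}) and (\ref{i2}) give the equation and both inequalities almost everywhere. The distributional Laplacian of a semiconcave function is a measure with nonpositive singular part, so the inequalities hold as distributions.

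Let $m(\tau)=\tau(\inf l(\cdot,\tau)-n/2)$. By Proposition \ref{confine} the infimum is attained in a compact set, locally uniformly in $\tau$. Hence $m$ is continuous. At a minimum point $\Delta\hat l\ge0$, so (\ref{i1}) gives $\partial_\tau(\tau(\hat l-n/2))\le0$. Thus the upper right Dini derivative of $m$ is nonpositive, and $m$ is nonincreasing. The constant curve at $p$ shows that $\limsup_{\tau\to0}m\le0$. \qed

\Def{4} Let $\gamma_v$ be the $\cL$-geodesic from $(p,0)$ with initial vector $v$, and put $\exp^\tau(v)=\gamma_v(\tau)$ where this is defined. It is smooth in $(v,\sqrt\tau)$ on an open domain. Let $\Omega(\tau)\subset T_pM$ be the set of $v$ such that $\gamma_v$ exists on $[0,\tau]$, is the only minimizer with its endpoints, and $d\exp^\tau$ is invertible at $v$.

\begin{lem}\label{inj}
{\rm(a)} The set $\{(v,\tau):v\in\Omega(\tau)\}$ is open. The map $(v,\tau)\mapsto(\exp^\tau v,\tau)$ takes it diffeomorphically onto an open set on which $l$ is smooth.

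{\rm(b)} The complement of $\exp^\tau(\Omega(\tau))$ in $M$ has measure zero.

{\rm(c)} If $\gamma_v$ is minimal on $[0,\tau]$, then $v\in\Omega(s)$ for $0<s<\tau$.
\end{lem}
\Pf Given Proposition \ref{exist}, the classical arguments apply (cf.\ [Y, Lemmas 2.8, 2.9, 2.14]).

(a) Let $v\in\Omega(\tau)$ and $(v_j,\tau_j)\to(v,\tau)$. Let $v_j'$ be the initial vector of any minimizer ending at $(\exp^{\tau_j}v_j,\tau_j)$. By compactness and uniqueness, $v_j'\to v$. By the inverse function theorem, $v_j'=v_j$ for large $j$. This proves openness, and the other claims follow.

(b) If $l(\cdot,\tau)$ is differentiable at $q$, each minimizer ending at $q$ has $\dot\gamma(\tau)=\nabla l$, so there is only one. Now use the theorems of Rademacher and Sard.

(c) A second minimizer ending at $(\gamma_v(s),s)$, followed by $\gamma_v|_{[s,\tau]}$, would be a minimizer which is not smooth. A nonzero Jacobi field vanishing at times $0$ and $s$, extended by zero, would be a null vector of $I$. As $I\ge0$ on fields vanishing at both ends, this extension would solve the Jacobi equation throughout, which is impossible. \qed

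\section{The Reduced Volume I}

\Def{5} Put $w=(4\pi\tau)^{-n/2}e^{-l}$. The {\it reduced volume} is
$$V(\tau)=\int_Mw(q,\tau)\,dq.$$
In the notation of [Y], $V=(4\pi)^{-n/2}\tilde V$. For $v\in\Omega(\tau)$, let $J(v,\tau)$ be the Jacobian of $\exp^\tau$ with respect to $g(0)_p$ and $g(\tau)$, and put $\Theta(v,\tau)=w(\gamma_v(\tau),\tau)J(v,\tau)$.

\medskip
The next lemma is Perelman's Jacobian comparison.

\begin{lem}\label{jac}
For $v\in\Omega(\tau)$ we have $\partial_\tau\log\Theta=\Delta l-\Delta\hat l\le0$, where $\hat l$ is the barrier at $(\gamma_v(\tau),\tau)$. Moreover, $\Theta(v,\tau)\le\pi^{-n/2}e^{-|v|^2}$.
\end{lem}
\Pf Since $\dot\gamma_v=\nabla l$ and $\partial_\tau dq=R\,dq$, we have $\partial_\tau\log J=\Delta l+R$. By (\ref{i2}),
$$\partial_\tau\log\Theta=-\frac n{2\tau}-l_\tau-|\nabla l|^2+\Delta l+R=\Delta l-\Delta\hat l\le0.$$
By Lemma \ref{inj}(c) this holds at all times $s\in(0,\tau]$. In normal coordinates at $p$ we have $\gamma_v(s)=2\sqrt s\,v+O(s)$, locally in $C^1$ with respect to $v$. Hence $s^{-n/2}J(v,s)\to2^n$ as $s\to0$. Also $l(\gamma_v(s),s)=\cL(\gamma_v|_{[0,s]})/(2\sqrt s)\to|v|^2$. So $\Theta(v,s)\to\pi^{-n/2}e^{-|v|^2}$. \qed

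\begin{theo}\label{mono}
On every complete backward Ricci flow, $V$ is nonincreasing, $0<V\le1$, and $V(\tau)\to1$ as $\tau\to0$. For $0<\tau_1<\tau_2<T$,
\begin{equation}\label{diff}
V(\tau_2)-V(\tau_1)=-\int_{\tau_1}^{\tau_2}\!\!\int_M\Big(l_\tau-R+\frac n{2\tau}\Big)w\,dq\,d\tau,
\end{equation}
and the integral converges absolutely.
\end{theo}
\Pf By Lemma \ref{inj}, $V(\tau)=\int_{\Omega(\tau)}\Theta\,dv$. This is at most $1$ by Lemma \ref{jac}. Since $\Omega(\tau_2)\subset\Omega(\tau_1)$,
\begin{equation}\label{drop}
V(\tau_1)-V(\tau_2)=\int_{\Omega(\tau_2)}\big(\Theta(v,\tau_1)-\Theta(v,\tau_2)\big)dv+\int_{\Omega(\tau_1)\setminus\Omega(\tau_2)}\Theta(v,\tau_1)\,dv,
\end{equation}
and both terms are nonnegative. Taking $g(0)$-geodesics as competitors $\beta$ gives $l\le(1+C\tau)d^2(p,\cdot,0)/(4\tau)+C\tau$ on $B_1(p,0)$ for small $\tau$. Hence $V(\tau)\to1$.

By (\ref{HJ}), almost everywhere
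$$\partial_\tau(w\,dq)=-\Big(l_\tau-R+\frac n{2\tau}\Big)w\,dq=\frac12\Big(R+|\nabla l|^2+\frac{l-n}\tau\Big)w\,dq.$$
On $[\tau_1,\tau_2]$ both $R$ and $l$ are bounded below, so this is at least $-Cw\,dq$, which is integrable. Integrate over $E\times[\tau_1,\tau_2]$ for compact $E$, and let $E$ exhaust $M$. Monotone convergence gives (\ref{diff}) and the absolute convergence. \qed

\begin{theo}\label{rigid}
Suppose that $V(\tau_1)=V(\tau_2)$ for some $0<\tau_1<\tau_2<T$, or that $V(\tau_2)=1$. Then $(M,g(0))$ is isometric to ${\bf R}^n$ and $g(s)=g(0)$ for all $s\in[0,\tau_2]$. Conversely, such a flow has $V=1$ on $(0,\tau_2]$.
\end{theo}
\Pf The converse is clear, and by Theorem \ref{mono} the second hypothesis implies the first. Rescale so that $\tau_2=1$, and put $U=\Omega(1)$. Both terms in (\ref{drop}) vanish. By continuity, $\Theta(v,\cdot)$ is constant on $[\tau_1,1]$ for every $v\in U$. Also $\Omega(\tau_1)\setminus U$ has measure zero, and since $\Omega(\tau_1)$ is open,
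\begin{equation}\label{dense}
\Omega(\tau_1)\subset\overline U.
\end{equation}

\noindent{\bf Part 1} {\it The metric along the geodesics.} Let $v\in U$. At $(\gamma_v(1),1)$ the Hessian of $\hat l-l$ is nonnegative, and it has trace zero by Lemma \ref{jac}. So it vanishes. Let $E$ be a combination of the fields $E_i$ with constant coefficients. For every field $Y$ with $Y(0)=0$ and $Y(1)=E(1)$,
$$I(\theta E,\theta E)=\nabla^2\hat l(E(1),E(1))=\nabla^2l(E(1),E(1))\le I(Y,Y).$$
Thus $\theta E$ minimizes $I$ for its boundary values, and is a Jacobi field. The Jacobi field $\theta\mapsto d\exp^{\theta^2}|_v(\xi)$ has value $0$ and derivative $2\xi$ at $\theta=0$. It therefore equals $2\theta E$, where $E(0)=\xi$. As $|E|$ is constant,
\begin{equation}\label{flat}
(\exp^s)^*g(s)=4s\,g(0)_p\quad\mbox{on }U,\qquad0<s\le1.
\end{equation}

\noindent{\bf Part 2} {\it The set $U$ is dense.} By (\ref{flat}), $g(s)$ is flat near $\gamma_v(s)$ for $v\in U$. By (\ref{geo}) we then have $|\beta'|\equiv2|v|$, so $\cL(\gamma_v|_{[0,1]})=2|v|^2$. Let $v_j\in U$ converge to $v$. By Proposition \ref{confine} the curves $\gamma_{v_j}|_{[0,1]}$ lie in a compact set. By Proposition \ref{exist} they subconverge to a minimizer with initial vector $v$. Lemma \ref{inj}(c) now gives $\overline U\subset\Omega(s)$ for all $s\in(0,1)$. Together with (\ref{dense}), this shows that $\overline U=\Omega(\tau_1)$ is open, closed and nonempty. Hence $\overline U=T_pM$.

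For $s\in(0,1)$, the map $\exp^s$ is thus defined and injective on all of $T_pM$, and (\ref{flat}) holds everywhere by continuity. A local isometry from a complete manifold to a connected one is a covering. So $(M,g(s))$ is isometric to ${\bf R}^n$. In particular $Ric=0$, and $g$ is constant on $[0,1]$. \qed

\begin{rk}\rm
Completeness cannot be dropped. On the static flat double cover of ${\bf R}^2\setminus\{0\}$ we have $\big|d(p,q)-|q|\big|\le|p|$, and hence $V(\tau)\to2$ as $\tau\to\infty$.
\end{rk}

\section{The Reduced Volume II}

We now let the base vary. Write $w(p,\sigma;q,\tau)=(4\pi h)^{-n/2}e^{-l(p,\sigma;q,\tau)}$ and $V(p,\sigma;\tau)=\int_Mw\,dq$. The next theorem is a counterpart of the base point estimates for the Nash entropy of Hein and Naber [HN] and Bamler [B]. Its use for $\epsilon$-regularity follows their strategy.

\begin{theo}\label{base}
Let $0\le\sigma_1\le\sigma_2<\tau<T$, and let $\Gamma$ be a path in $M\times[0,\sigma_2]$ from $(x_1,\sigma_1)$ to $(x_2,\sigma_2)$. Then
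\begin{equation}\label{harnack}
V(x_2,\sigma_2;\tau)\ge V(x_1,\sigma_1;\tau)-\frac{\cD_{\sigma_2}(\Gamma)}{\sqrt{4\pi(\tau-\sigma_2)}}.
\end{equation}
\end{theo}
\Pf Put $h=\tau-\sigma_2$. We first show that $V(\cdot,\sigma_2;\tau)$ is $(4\pi h)^{-1/2}$-Lipschitz for $g(\sigma_2)$. Let $c(a)$ be a unit speed geodesic. The function $(a,q)\mapsto w(c(a),\sigma_2;q,\tau)$ is locally Lipschitz. Where its $a$-derivative exists, Lemma \ref{ident} gives $\partial_aw=h^{-1/2}\langle v,c'\rangle w$, with $v$ the initial vector of a minimizer. By Lemmas \ref{inj} and \ref{jac}, for almost every $a$,
$$\int_M(\partial_aw)_+\,dq\le\frac1{\sqrt h}\int_{T_{c(a)}M}\langle v,c'\rangle_+\,\pi^{-n/2}e^{-|v|^2}dv=\frac1{\sqrt{4\pi h}}.$$
Integrating in $a$ gives the Lipschitz bound.

Next fix $q$. The function $w(\cdot,\cdot;q,\tau)$ is bounded on $M\times[0,\sigma_2]$ by (\ref{chen}). By (\ref{i3}), its lower barrier $\hat w=(4\pi(\tau-\sigma))^{-n/2}e^{-\hat l}$ satisfies, at the point of contact,
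$$(-\partial_\sigma-\Delta_p)\hat w=\Big(\hat l_\sigma+\Delta_p\hat l-|\nabla_p\hat l|^2-\frac n{2(\tau-\sigma)}\Big)\hat w=0.$$
So $w(\cdot,\cdot;q,\tau)$ is a subsolution. Apply (\ref{compare}) and integrate over $q$. With $\nu=\nu_{x_1,\sigma_1;\sigma_2}$ we obtain
$$V(x_1,\sigma_1;\tau)\le\int_MV(\cdot,\sigma_2;\tau)\,d\nu\le V(x_2,\sigma_2;\tau)+\frac1{\sqrt{4\pi h}}\int_Md(x_2,\cdot,\sigma_2)\,d\nu.$$
Now (\ref{W1}) gives (\ref{harnack}). \qed

Put $P(x,s,r)=B_r(x,s)\times[s,s+r^2]$. We shall use three standard facts about pointed complete backward flows $(M_j,g_j,x_j)$ with $|Rm|\le4$ on $P(x_j,0,A_j)$, where $A_j\to\infty$.
\begin{enumerate}
\item For large $j$, $|\nabla^mRm|\le C(n,m)$ on $B_{A_j/2}(x_j,0)\times[0,2]$ (Shi [S]).
\item If the balls of some fixed radius about $x_j$ have $g_j(0)$-volume bounded away from zero, then so does the injectivity radius of $g_j(0)$ at $x_j$ ([CGT]).
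\item In that case a subsequence converges smoothly, in the pointed sense, to a complete flow on $[0,2)$ (Hamilton [H]; see [KL, Appendix E] for this local form).
\end{enumerate}

\begin{theo}\label{epsreg}
There is $\epsilon=\epsilon(n)>0$ such that the following holds on every complete backward Ricci flow. If $V(p,0;\tau)\ge1-\epsilon$ for some $\tau\in(0,T)$, then $|Rm|\le(\epsilon^2\tau)^{-1}$ on $P(p,0,\epsilon\sqrt\tau)$.
\end{theo}
\Pf We may take $\tau=1$. Suppose that there are counterexamples for a sequence $\epsilon=\epsilon_j\to0$. Below, $C$ depends only on $n$.

\medskip\noindent{\bf Part 1} {\it Choice of a point.} We use the following step. Suppose that $Q\ge r^{-2}$, that $|Rm|(x,s)\le Q$, and that $|Rm|(y,s_*)>Q$ for some $(y,s_*)\in P(x,s,r)$. Go from $(x,s)$ to $(y,s)$ along a minimal $g(s)$-geodesic, and then along $\{y\}\times[s,s_*]$. Stop at the first point $(x',s')$ where $|Rm|=Q$. The path traversed satisfies
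\begin{equation}\label{step}
\cD_{s'}\le r+Cr^2\sqrt Q+\sqrt{2n}\,r\le Cr^2\sqrt Q.
\end{equation}

Fix a counterexample with $\epsilon$ small. If $|Rm|(p,0)\ge\epsilon^{-2}$, put $(y_0,s_0)=(p,0)$. Otherwise obtain $(y_0,s_0)$ from $(p,0)$ by the step with $r=\epsilon$ and $Q=\epsilon^{-2}$. Let $A=\epsilon^{-1/4}$. Given $(y_k,s_k)$, put $Q_k=|Rm|(y_k,s_k)$ and $r_k=AQ_k^{-1/2}$. If $|Rm|\le4Q_k$ on $P(y_k,s_k,r_k)$, stop. Otherwise obtain $(y_{k+1},s_{k+1})$ by the step with $r=r_k$ and $Q=4Q_k$.

We have $Q_k\ge4^k\epsilon^{-2}$. So all times involved are at most $\epsilon^2+\sum r_k^2\le3\epsilon^{3/2}\le\frac12$. Let $\Gamma_k$ be the whole path from $(p,0)$ to $(y_k,s_k)$. By (\ref{step}) and the monotonicity of $\cD_\tau$ in $\tau$,
\begin{equation}\label{total}
\cD_{s_k}(\Gamma_k)\le C\epsilon+CA^2\sum_iQ_i^{-1/2}\le C\sqrt\epsilon.
\end{equation}
Apply (\ref{noshortcut}) to the reverse of $\{p\}\times[0,s_k]$ followed by $\Gamma_k$. It shows that $d(p,y_k,s_k)$ is bounded independently of $k$. By Lemma \ref{cutoff} the points $(y_k,s_k)$ lie in a compact set, on which the curvature is bounded. So the process stops. At the final point, (\ref{total}) and Theorem \ref{base} give $V(y_k,s_k;1)\ge1-C\sqrt\epsilon$.

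Translate $s_k$ to $0$ and rescale by $Q_k$. We obtain complete flows $(M_j,g_j,x_j)$ with $|Rm|(x_j,0)=1$ and $|Rm|\le4$ on $P(x_j,0,A_j)$, where $A_j\to\infty$. By Theorem \ref{mono}, their reduced volumes based at $(x_j,0)$ satisfy $V_j(1)\to1$.

\medskip\noindent{\bf Part 2} {\it The limit.} Fix $D>0$. By fact 1 and (\ref{speed}), for large $j$ the $\cL$-geodesics on $[0,1]$ with $|v|\le D$ have $|\beta'|\le C(1+D)$ and stay in a ball $B_{C(1+D)}(x_j,0)$. Let $S_j$ be the image of $\Omega_j(1)\cap\{|v|\le D\}$ under $\exp^1$. By Lemma \ref{jac},
\begin{equation}\label{mass}
\int_{S_j}w_j(q,1)\,dq\ge V_j(1)-\eta(D),\qquad\eta(D)=\int_{|v|>D}\pi^{-n/2}e^{-|v|^2}dv.
\end{equation}
On $S_j$ we have $l_j\ge-C$, and the metrics $g_j(0)$ and $g_j(1)$ are uniformly equivalent there. One choice of $D$ with $\eta(D)<\frac12$ therefore gives the volume bound needed in fact 2. By fact 3, a subsequence converges to a complete flow $(M_\infty,g_\infty,x_\infty)$ with $|Rm|(x_\infty,0)=1$.

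Now let $D$ be arbitrary. The minimizers ending in $S_j$ stay in a ball of fixed radius and have bounded speed. Transplanted to $M_\infty$, they are competitors for $l_\infty$. Hence $l_\infty\le l_j+o(1)$ uniformly on the image of $S_j$. By (\ref{mass}), $V_\infty(1)\ge1-\eta(D)$. Letting $D\to\infty$ gives $V_\infty(1)=1$. By Theorem \ref{rigid}, $g_\infty(0)$ is flat, a contradiction. \qed

\begin{cor}\label{gap}
If $T=\infty$ and $\lim_{\tau\to\infty}V(p,0;\tau)\ge1-\epsilon(n)$ for some $p$, then the flow is the static Euclidean space.
\end{cor}
\Pf By monotonicity, Theorem \ref{epsreg} applies for every $\tau$. Letting $\tau\to\infty$ shows that the flow is flat. Hence it is static and $l=d^2(p,\cdot)/(4\tau)$. If $M$ is not ${\bf R}^n$, it is covered by the quotient of ${\bf R}^n$ by the cyclic group of an isometry without fixed points. Such an isometry translates a line, so balls of radius $r$ about $p$ have volume $O(r^{n-1})$. Then $V(\tau)=O(\tau^{-1/2})$, contrary to the hypothesis. \qed

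\end{document}
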